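\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\newtheorem{corx}[thmx]{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}

\title{Fixed points of commuting homeomorphisms of hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be commuting homeomorphisms of a compact surface of negative Euler characteristic, both isotopic to the identity. We show that $f$ and $g$ have a common fixed point. This was known for flows by work of Lima, and for $C^1$ diffeomorphisms by work of Franks, Handel, and Parwani. We also show that any two commuting homeomorphisms of a compact surface of nonzero Euler characteristic have a common periodic point.
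\end{abstract}

\maketitle

\section{Introduction}

Let $f$ and $g$ be commuting homeomorphisms of a compact connected surface $M$ with $\chi(M)\neq0$. If $f$ and $g$ belong to commuting flows, they have a common fixed point by a theorem of Lima \cite{Lima}. Bonatti proved the same for diffeomorphisms of closed surfaces that are $C^1$-close to the identity \cite{Bon89,Bon90}. Firmo extended this to commuting families, and asked whether it holds for homeomorphisms that are $C^0$-close to the identity \cite{Firmo}.

Building on work of Handel \cite{Handel}, Franks, Handel, and Parwani removed the closeness assumption \cite{FHP1,FHP2}. They showed that an abelian group of $C^1$ diffeomorphisms of a closed oriented surface of genus at least two has a finite orbit, and that it has a fixed point if its elements are isotopic to the identity. Rib\'on treated nilpotent groups of $C^1$ diffeomorphisms \cite{Ribon}. Our main theorem is that for a pair of maps, no differentiability is needed.

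\begin{thmx}\label{A}
Let $M$ be a compact connected surface with $\chi(M)<0$. Any two commuting homeomorphisms of $M$ that are isotopic to the identity have a common fixed point.
\end{thmx}

In particular, Firmo's question has a positive answer for pairs of maps when $\chi(M)<0$. We do not treat three or more maps. For arbitrary isotopy classes we obtain the following.

\begin{thmx}\label{B}
Let $M$ be a compact connected surface with $\chi(M)\neq0$. Any two commuting homeomorphisms of $M$ have a common periodic point.
\end{thmx}

Finite orbits of an action correspond to compact leaves of its suspension, which gives a topological counterpart to the stability theorem of \cite{Bon90}.

\begin{corx}
If $M$ is a compact connected surface with $\chi(M)\ne0$, then every topological foliated $M$-bundle over the $2$-torus has a compact leaf.
\end{corx}

The proofs in \cite{FHP1,FHP2} rest on a Thurston normal form relative to the fixed set. This exists because a $C^1$ map is isotopic to the identity, relative to its fixed set, near the accumulation points of that set. For a homeomorphism, the complement of the fixed set is a surface of infinite type with no control near its ends.

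A similar lack of control arises in Buckminster's work on endperiodic maps \cite{Buck}, which adapts arguments of Handel and Thurston \cite{HT}. There, fixed points of an arbitrary homeomorphism of an infinite type surface are found as follows. Over a compact subsurface, a lift must move distant points far unless it commutes with a deck transformation. This leaves room to change the lift, without creating fixed points, into a map with sinks or sources at infinity, and the Lefschetz--Hopf theorem then applies. Our proofs of the background Lemmas \ref{index} and \ref{compact} use parts of this argument.

The proof of Theorem \ref{A} has two parts. In Section \ref{sec:bounded} we show that the lifted action of $\Z^2$ on $\Hy$ has a bounded orbit. If it did not, then most elements of $\Z^2$ would have fixed sets that drift along a common multicurve. By an index inequality, each such element has a fixed point lying in front of those of the others, as seen from a given complementary region. There are more elements than boundary curves of the region, and this is a contradiction. Comparing many elements of the group goes back to Lima, and linking numbers of commuting maps are also used in \cite{BFLM}. In Sections \ref{sec:pieces} and \ref{sec:fixed} we pass from a bounded orbit to a fixed point. This part follows the outline of \cite{FHP1}, with recurrence taking the place of differentiability.

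\section{Background}

Except in the final deductions of Theorems \ref{A} and \ref{B}, surfaces are connected and oriented, and homeomorphisms preserve orientation. We write $S^2=\R^2\cup\{\infty\}$. For the Nielsen--Thurston classification, see \cite{FM,Ivanov}.

\subsection{Homeomorphisms of the plane}\label{sec:plane}

Let $f$ be a homeomorphism of $\R^2$. If $f$ has a bounded orbit, then it has a fixed point (Brouwer \cite{Brouwer}). It has a fixed point in every invariant nonseparating continuum (Cartwright--Littlewood \cite{CL}). On any surface, a homeomorphism preserves each component of the complement of its fixed set (Brown--Kister \cite{BK}), and hence each component of the complement of any closed set of fixed points.

A closed set $F\subset\Fix(f)$ is \emph{unlinked} if some isotopy from the identity to $f$ fixes $F$ pointwise. Any two fixed points in the plane form an unlinked set. By \cite[Corollary 1.2]{BCL}, every closed unlinked set lies in a maximal one $F$. For such an $F$ and such an isotopy, no fixed point outside $F$ has a trajectory that is null-homotopic in $\R^2\setminus F$.

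\subsection{Nielsen classes}

Let $u$ be a self-map of a surface and $\wt u$ a lift to the universal cover. The \emph{centralizer} $Z(\wt u)$ is the group of deck transformations commuting with $\wt u$. The \emph{Nielsen class} of $\wt u$ is the projection of $\Fix(\wt u)$. It is open and closed in $\Fix(u)$, and is a copy of $\Fix(\wt u)/Z(\wt u)$. When it is compact, we write $\ind(\wt u)$ for its index. We call $\wt u$ \emph{good} if its centralizer is trivial, its class is compact, and $\ind(\wt u)\neq0$.

The next inequality is due to Jiang \cite{Jiang} and Jiang--Wang--Zhang \cite{JWZ}. We include a short proof by the method of \cite[Lemmas 3.3 and 3.4]{Buck}.

\begin{lemma}\label{index}
Let $u$ be a self-map of a compact surface $N$ with nonempty boundary. Every lift satisfies $\ind(\wt u)\leq1$, and $\ind(\wt u)\leq0$ if $Z=Z(\wt u)$ is nontrivial.
\end{lemma}

\begin{proof}
Cut $N$ into a disk along disjoint arcs. Their lifts cut $\wt N$ into compact tiles $\gamma t_0$. Call a tile \emph{bad} if it meets its image under $\wt u$. If $\gamma t_0$ is bad, then $\gamma^{-1}\wt u\gamma$ is one of the finitely many lifts that do not move $t_0$ off itself. So there are finitely many bad tiles modulo $Z$.

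Choose a compact connected union of tiles $Y\subset\wt N/Z$ that contains the bad ones, and that is not simply connected if $Z\neq1$. Let $\wt Y$ be a component of its preimage. Let $r\colon\wt N\to\wt Y$ be a $\pi_1(Y)$-equivariant retraction sending each complementary component to the arc that cuts it off.

Such an arc $a$ lies in a tile that is not bad, so $\wt u(a)$ misses $a$. If $\wt u(a)$ lies beyond $a$, then $r\wt u$ maps a neighborhood of $a$ into $a$, and $a$ is a sink of index $1$. Otherwise $r\wt u$ has no fixed point on $a$. Modulo $\pi_1(Y)$, the remaining fixed points of $r\wt u$ form a copy of the class of $\wt u$. Since $r\wt u$ is equivariantly homotopic to the identity, its class in $Y$ has index $\chi(Y)$ by the Lefschetz--Hopf theorem. Thus $\ind(\wt u)\leq\chi(Y)$.
\end{proof}

\begin{lemma}\label{compact}
Let $S$ be the complement of a compact totally disconnected set $K$ in a closed surface, with $\pi_1(S)$ nonabelian. Let $g_t$ be an isotopy of the closed surface preserving $K$, and let $\wt g_t$ be a lift to $\wt S$, with centralizer $Z$. Suppose either that $K=\varnothing$, or that $Z=1$ and the fixed points of $g_0$ in $K$ are isolated in $K$. Then $\bigcup_t\Fix(\wt g_t)$ is compact modulo $Z$. In particular, if $\wt g_0$ is good, so is $\wt g_1$.
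\end{lemma}

\begin{proof}
Suppose $\wt g_{t_k}(y_k)=y_k$. The projections of the $y_k$ cannot accumulate at a point of $K$ that is not fixed. Nor can they accumulate at a fixed puncture, since a loop about it would give a nontrivial element of $Z$. So along a subsequence, $t_k\to t$ and $\gamma_ky_k\to y$ for some deck transformations $\gamma_k$. For large $k$, the lift $\gamma_k\wt g_t\gamma_k^{-1}$ is the one fixing $y$. Hence these $\gamma_k$ lie in a single coset of $Z$. The last claim is homotopy invariance of the index.
\end{proof}

\begin{lemma}\label{two}
Let $g$ be a homeomorphism of $S^2$ preserving a nonempty compact totally disconnected set $K$ that contains no fixed point. Then at least two Nielsen classes of $g$ on $S=S^2\setminus K$ have good lifts.
\end{lemma}

\begin{proof}
The set $\Fix(g)$ is compact in $S$ and has index $2$, and there are finitely many classes. Choose a compact set $C\supset\Fix(g)$ in $S$ that carries paths and homotopies showing that the points of each class are equivalent. For each class with nontrivial centralizer, let $C$ also carry an essential loop based in the class and a based homotopy from this loop to its image.

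Cover $K$ by the interiors of disjoint closed disks $V_j$ that meet $K$, miss $C$, and satisfy $g(V_j)\cap V_j=\varnothing$. Let $N$ be the complement of these interiors, and let $r\colon S\to N$ be a retraction with $r(V_j\setminus K)\subset\partial V_j$. Then $u=rg|_N$ has the same fixed points as $g$, and each class of $u$ is a union of classes of $g$. By Lemma \ref{index}, at least two classes of $u$ have index $1$ and trivial centralizer. Each contains a class of $g$ of positive index, whose centralizer is trivial by the choice of $C$.
\end{proof}

\subsection{Finite sets of fixed points}\label{sec:tuples}

Let $f$ be a homeomorphism of $S^2$ and $T$ a tuple of distinct fixed points. We write $f_T$ for the mapping class of $f$ on $S^2\setminus T$. Since it fixes every puncture of a sphere, $f_T$ either has a pseudo-Anosov component or is a multitwist. If $T'\subset\Fix(f)$ is close to $T$, then a homeomorphism supported in small disks and taking $T$ to $T'$ conjugates $f_T$ to $f_{T'}$, by the Alexander trick. In this sense $f_T$ is \emph{locally constant} in $T$.

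Given a homeomorphism $g$, a tuple is \emph{minimal} if it lies in a minimal set for the diagonal action of $g$. If its entries are distinct, the same holds throughout its orbit closure. In a product of minimal sets of $g$, the minimal tuples are dense. Indeed one exists, and its images under the maps $g^{a_1}\times\dots\times g^{a_n}$ are again minimal.

\section{The proof of Theorem \ref{A}}

\subsection{Finding a bounded orbit}\label{sec:bounded}

We work in slightly greater generality for the sake of Theorem \ref{B}. Let $M=\Hy/\Gamma$ be a hyperbolic surface with $\chi(M)<0$ and compact convex core. Let $A=\Z^2$ act on $\Hy$ by homeomorphisms that commute with $\Gamma$. For $v\in A$, the vector field $X_v(z)=\exp_z^{-1}(vz)$ descends to $M$. Call $v$ \emph{admissible} if the zeros of $X_v$ in $M$ form a compact set and if, along a simple curve going around each funnel far from the core, $X_v$ is homotopic through nonvanishing fields to the tangent field. If $M$ is closed, every element is admissible.

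\begin{theorem}\label{bounded}
If infinitely many primitive elements of $A$ are admissible, then some primitive element has a fixed point whose $A$-orbit is bounded.
\end{theorem}

For the rest of this subsection, suppose not. Fix pairwise independent admissible primitive elements $v_1,\dots,v_n$ with $n>5|\chi(M)|+2$, and let $K_i=\Fix(v_i)\subset\Hy$. Each $K_i$ is invariant under $A$ and $\Gamma$, and is compact modulo $\Gamma$. A point of $K_i\cap K_j$ with $i\ne j$ would have a finite orbit, so these sets are a positive distance apart.

Fix $\Gamma$-equivariant isotopies from the identity to the $v_i$, which exist by \cite{Epstein}. Choose $\varepsilon>0$ so that for every $j$ and every $x\in K_j$, the $\varepsilon$-ball about $x$ and its images under $v_j^{\pm1}$ lie in a ball that misses all the other $K_i$.

Let $i\neq j$. An \emph{$i$-chain in $K_j$} is a sequence in $K_j$ in which each step is either an application of $v_i^{\pm1}$ or a \emph{jump} of length less than $\varepsilon$. Together with a point $y\in K_i$, it determines a path $(x(t),y(t))$ of pairs of distinct points. During a jump, $x$ moves along a geodesic segment and $y$ stays put. During a step $v_i^{\pm1}$, both points follow the isotopy of $v_i$ forwards or backwards, so that $y$ traces a loop of uniformly bounded size.

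Given an oriented geodesic $\ell$, use Fermi coordinates to identify $\Hy$ with $\mathbb C$, so that $\ell$ is the real axis and the \emph{height} of a point is its signed distance from $\ell$. A chain $\xi=(\xi_m)_{m\in\Z}$ is \emph{periodic along $\ell$} if $\xi_{m+p}=\gamma\xi_m$ for all $m$, where $p>0$ and $\gamma\in\Gamma$ translates $\ell$ to the right. For such an $i$-chain and for $y\in K_i$, let $s_\xi(y)$ be the total change of $\arg(x(t)-y(t))$. It is an odd multiple of $\pi$, and it records on which side of $y$ the chain passes.

\begin{lemma}\label{side}
Let $\xi$ be an $i$-chain in $K_j$ that is periodic along $\ell$.
\begin{enumerate}
\item The function $s_\xi$ equals $\pi$ at sufficiently high points of $K_i$ and $-\pi$ at sufficiently low points. The thresholds depend only on a horizontal strip containing $\xi$.
\item The function $s_\xi$ is constant along $j$-chains in $K_i$.
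\item If $\eta$ is a $j$-chain in $K_i$ that is periodic along $\ell$, then $s_\xi(\eta_0)=-s_\eta(\xi_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y$ is high, then $y(t)$ is above $x(t)$ at all times, so the argument runs from $-\pi$ to $0$. The low case is symmetric, and this proves (1).

Let $\eta$ be any $j$-chain in $K_i$. The pairs $(\xi_m,\eta_k)$ and the paths between them map a square grid to the space of pairs of distinct points. We claim that the boundary of each unit square is null-homotopic.

For two jumps this is clear. For a jump of $x$ along a segment $\sigma$ and a step $v_j^{\pm1}$ of $y$, apply the isotopy to $\sigma\times\{y\}$. By the choice of $\varepsilon$, the paths $v_j^{\pm1}(\sigma)$ and $\sigma$ are homotopic in the complement of $K_i$, as required. The case with the roles reversed is the same. In the last case, since $v_i$ and $v_j$ commute, the square is obtained by applying a loop of $\Gamma$-equivariant homeomorphisms to a pair. Its winding number does not depend on the pair, and it vanishes for a pair $(z,\gamma z)$ with $\gamma z$ far from $z$.

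Thus $\arg(x-y)$ has a real-valued lift $\theta$ on the grid. A given step of $\eta$ changes $\theta$ by an amount tending to zero as $m\to\pm\infty$, which proves (2).

For (3), we may assume that $\xi_{m+p}=\gamma\xi_m$ and $\eta_{k+q}=\gamma\eta_k$ with the same $\gamma$. On a half-plane of the grid where $m/p-k/q$ is very large, $\theta$ is close to a single multiple $\theta_+$ of $\pi$. Where it is very negative, $\theta$ is close to a multiple $\theta_-$. Then $s_\xi(\eta_0)=\theta_+-\theta_-$ and $s_\eta(\xi_0)=\theta_--\theta_+$.
\end{proof}

\begin{lemma}\label{axes}
After discarding at most $|\chi(M)|$ indices, there is a geodesic multicurve in $M$ with the following property. The $A$-orbit of each $x\in K_j$ stays within bounded distance of exactly one geodesic over the multicurve, called the axis of $x$. The set $K_j(\ell)$ of points of $K_j$ with axis $\ell$ is invariant under $A$ and under jumps, and is compact modulo the stabilizer of $\ell$.
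\end{lemma}

\begin{proof}
Choose a finite index subgroup $A'<A$ contained in every $\langle v_i,v_j\rangle$ with $i\ne j$. Consider the equivalence relation on $K_j$ generated by $A'$ and by jumps. Its classes are open, so there are finitely many modulo $\Gamma$, and each is compact modulo its stabilizer. Each is unbounded, so its stabilizer is nontrivial. Let $\mathcal G_j$ be the set of axes of nontrivial elements of these stabilizers.

For $i\ne j$, every element of $A'$ acts on $K_j$ as a power of $v_i$. So each $\ell\in\mathcal G_j$ carries a periodic $i$-chain $\xi$ in $K_j$. Suppose that $\delta$ stabilizes the class of $y\in K_i$ and that its axis crosses $\ell$. For large $k$, one of the points $\delta^{\pm k}y$ is high and the other is low, and they are joined by a $j$-chain. This contradicts Lemma \ref{side}. Hence no geodesic of $\mathcal G_i$ crosses one of $\mathcal G_j$.

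If two geodesics of $\mathcal G_j$ cross, their projections fill a subsurface of negative Euler characteristic. For different $j$ these subsurfaces are disjoint, so this happens for at most $|\chi(M)|$ indices, which we discard. The remaining $\mathcal G_j$ together project to a multicurve. A noncyclic subgroup of $\Gamma$ has crossing axes, so the remaining stabilizers are cyclic, and each class lies within bounded distance of one axis. Finally, each element of $A$ moves the points of $K_j$ a bounded distance, and so preserves axes.
\end{proof}

From now on we use only the remaining indices. Let $\Lambda$ consist of the curves whose lifts occur as axes for at least two indices. Call $i$ \emph{shared} if all axes of points of $K_i$ lie over $\Lambda$. A geodesic multicurve has at most $3|\chi(M)|$ components, so more than $|\chi(M)|+2$ indices are shared.

Let $\Sigma$ be a component of the convex core cut along $\Lambda$, and let $\wt\Sigma\subset\Hy$ be a lift. Note that $\Sigma$ has at most $|\chi(M)|+2$ boundary curves. Orient each boundary geodesic $\ell$ of $\wt\Sigma$ so that $\wt\Sigma$ lies above it, and let $\gamma_\ell$ generate its stabilizer.

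Suppose that $F\subset K_i$ is open and closed, is invariant under $\gamma_\ell$, and contains all points of height at least $R$ and none of height at most $-R$. Choose a $\gamma_\ell$-invariant vector field that agrees with $X_{v_i}$ between heights $\pm R$ and points to the right outside a wider strip. The \emph{capped index} of $F$ is the total index, modulo $\gamma_\ell$, of its zeros that lie in $F$ or above height $R$. By homotopy invariance, this does not depend on the choices.

The next lemma picks out the fixed points of $v_i$ that lie in front of the other fixed sets along $\ell$.

\begin{lemma}\label{front}
Let $i$ be shared, and let $\ell$ be a boundary geodesic of $\wt\Sigma$ lying over $\Lambda$. There are a set $F_\ell\subset K_i$ as above and a nonempty family of $i$-chains periodic along $\ell$, called test chains, such that:
\begin{enumerate}
\item for $j\neq i$, every point of $K_j(\ell)$ is joined by an $i$-chain to a test chain;
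\item $s_\xi=\pi$ on $F_\ell$ for every test chain $\xi$;
\item $K_i\setminus F_\ell$ lies in an $A$-invariant set whose height is bounded above;
\item the capped index of $F_\ell$ is at most $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=v_i$ and $\gamma=\gamma_\ell$. Let $P=\bigcup_{j\neq i}K_j(\ell)$, which is nonempty and lies in a horizontal strip. A ray is \emph{rising} if its height tends to $+\infty$. Say that $y\in K_i$ is \emph{in front of $P$} if some rising ray from $y$ in $\Hy\setminus P$ is homotopic to its image under $v$ through such rays. The set $F$ of these points is open and closed in $K_i$, and contains all high points. It is invariant under $\gamma$ and under $A$, because $A$ preserves $P$ and each end of the annulus $\Hy/\gamma$.

We now replace $P$ by a discrete set. Each $K_j(\ell)/\gamma$ splits into finitely many classes under $i$-chains. The $v$-orbits in $P$ are unbounded. So each class contains an orbit segment that closes up in $\Hy/\gamma$ to within any given error, and winds a nonzero number of times. Close up one segment in each class by a $\gamma$-equivariant perturbation $v'$ of $v$ that is supported in tiny disks near $P$. Then $\Fix(v')=K_i$, and $v'$ preserves a set $P'\subset P$ that is finite modulo $\gamma$. The orbits in $P'$, ordered from left to right, are our test chains, and (1) holds. Let $F_\ell$ be the set of points of $K_i$ that are in front of $P'$ for $v'$.

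To prove (2), let $y\in F_\ell$. There is a path $\sigma$ from $y$ to a very high point $z$ such that $v'(\sigma)$ is homotopic in $\Hy\setminus P'$ to $\sigma$ followed by the trajectory of $z$. For $x\in P'$, let $\varphi(x)$ be the change of $\arg(x-\cdot)$ along $\sigma$. Apply the isotopy to $\{x\}\times\sigma$, and then run $z$ back along its trajectory. This shows that the changes of angle for $(x,y)$ and for $(x,z)$ differ by $\varphi(v'x)-\varphi(x)$. Now sum along a test chain $\xi$. Since $\varphi$ tends to zero at both ends and $z$ is high, we get $s_\xi(y)=\pi$. In particular, $F_\ell$ contains no low points.

A ray and homotopy showing that $y\in F$ stay a positive distance from $P$. So they show that $y\in F_\ell$ whenever the perturbation is small enough. It follows that $F$ contains no low points. Modulo $\gamma$, finitely many rays therefore account for all points of $F$ that are not high, up to adding short initial segments. Hence we may choose the perturbation so that $F\subset F_\ell$, which gives (3).

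For (4), take $R$ large. Interpolate linearly in Fermi coordinates between $v'$, used between heights $\pm R$, and a small translation to the right, used beyond heights $\pm(R+1)$. The resulting map $u$ sends the complement of $P'$ to itself. Let $N$ be the compact annulus between heights $\pm(R+1)$, with tiny disks about $P'/\gamma$ removed. Compose $u$ with a retraction to get a self-map of $N$.

Consider a lift to $\wt N$ that slightly translates a lift of the top boundary circle. It has nontrivial centralizer. Its Nielsen class consists of the fixed points of $u$ that are in front of $P'$; the retraction adds none, because $u$ has no fixed points in $\Hy$ near $P'$ or at heights $\pm(R+1)$. Between heights $\pm R$ these are the points of $F_\ell$. Every fixed point above height $R$ is in front. None below height $-R$ is, since the computation for (2), with both ends of $\sigma$ run back along their trajectories, would give $-\pi=\pi$. So the index of this class is the capped index of $F_\ell$, and Lemma \ref{index} applies.
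\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Let $i$ be shared. Choose the data of Lemma \ref{front} equivariantly under $\pi_1(\Sigma)$. If a boundary geodesic $\ell$ of $\wt\Sigma$ does not lie over $\Lambda$, then it bounds a lifted funnel, and we set $F_\ell=K_i$. For $y\in K_i$, let $b(y)$ be the number of $\ell$ with $y\notin F_\ell$.

The half-planes below two different boundary geodesics have disjoint closures at infinity. So bounded neighborhoods of them have bounded intersection. Since $K_i$ contains no bounded orbit, Lemma \ref{front}(3) gives $b\leq1$.

We claim that $b$ vanishes somewhere. Perturb $X_{v_i}$ slightly on $M$ so that it has finitely many zeros, none on $\partial\Sigma$. Count a new zero as belonging to $F_\ell$ when the nearby old zeros do. Let $w_\ell$ be the capped index of the set of zeros above $\ell$, and put
\[
\delta_\ell=\sum_{y\bmod\gamma_\ell}\ind(y)\bigl(\mathbf 1_{F_\ell}(y)-\mathbf 1_{\text{above }\ell}(y)\bigr),
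\]
which is a finite sum. If $\ell$ lies over $\Lambda$, then $w_\ell+\delta_\ell$ is the capped index of $F_\ell$ and is at most $0$. Otherwise $w_\ell+\delta_\ell=0$, by admissibility. By the Poincar\'e--Hopf theorem, the zeros in $\Sigma$ have total index $\chi(\Sigma)+\sum w_\ell$, where the sum runs over the boundary curves of $\Sigma$. A point outside $\wt\Sigma$ lies below exactly one $\ell$. Therefore
\[
\sum_{y\bmod\pi_1(\Sigma)}\ind(y)\,(1-b(y))=\chi(\Sigma)+\sum(w_\ell+\delta_\ell)<0.
\]
As $b\leq1$, some $y\in K_i$ has $b(y)=0$.

The axis of this point is a boundary geodesic of $\wt\Sigma$. Otherwise it would lie strictly below some boundary geodesic $\ell$, and $\ell$ would lie over $\Lambda$ because funnels contain no closed geodesics. Take a test chain $\xi\subset K_j(\ell)$. The $v_j$-orbit of $y$ contains arbitrarily low points, so $s_\xi(y)=-\pi$ by Lemma \ref{side}. This contradicts $y\in F_\ell$.

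Thus each shared index selects a boundary curve of $\Sigma$, and two shared indices $i\ne j$ must select the same one. After translating, we have points $y\in K_i(\ell)$ and $x\in K_j(\ell)$, each lying in the set $F_\ell$ for its own index. Join $x$ by an $i$-chain to a test chain $\xi$ for $i$, and join $y$ by a $j$-chain to a test chain $\eta$ for $j$. Then
\[
s_\xi(\eta_0)=s_\xi(y)=\pi\qquad\text{and}\qquad s_\eta(\xi_0)=s_\eta(x)=\pi,
\]
contradicting Lemma \ref{side}(3).
\end{proof}

\subsection{A normal form from recurrence}\label{sec:pieces}

Now let $f$ and $g$ be commuting homeomorphisms of $\R^2$, generating a group $A$. Our next goal is the following.

\begin{prop}\label{lift}
Let $K\subset\Fix(f)$ be a nonempty finite union of compact minimal sets of $g$, none of which is a point. Then there are an $A$-invariant component $U$ of $\R^2\setminus K$ and commuting lifts $\wt f,\wt g$ to $\wt U$ such that $Z(\wt g)$ is trivial and $\Fix(\wt g)$ is compact and nonempty.
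\end{prop}

Until we come to the proof, assume that $K$ is totally disconnected, and put $S=\R^2\setminus K$. A \emph{curve} is an isotopy class of essential simple closed curves in $S$. It encloses an open and closed subset of $K$, and disjoint curves that enclose the same set are equal. For $m\neq0$, only finitely many open and closed subsets of $K$ are invariant under $g^m$.

A \emph{piece} is a surface $\Sigma=\operatorname{int}D_0\setminus(K\cup D_1\cup\dots\cup D_s)$ of the following kind. The $D_i$ are closed disks bounded by curves $c_i$. The disks $D_1,\dots,D_s$ are disjoint, lie in $\operatorname{int}D_0$, and cover the isolated points of $K\cap D_0$. The group $A$ fixes $c_0$ and permutes $c_1,\dots,c_s$, and $g$ fixes none of the latter. A large disk and small disks about the isolated points of $K$ give an example.

The group $A$ acts on a piece by mapping classes. The class of $f$ fixes every end, and that of $g$ fixes only the outer end. In particular $\pi_1(\Sigma)$ is nonabelian. A curve in $\Sigma$ other than the $c_i$ is \emph{interior}.

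\begin{lemma}\label{piece}
Some piece contains no nonempty finite $A$-invariant family of disjoint interior curves.
\end{lemma}

\begin{proof}
Minimize first the number of infinite minimal sets among the ends of $\Sigma$, and then $s$. Suppose $c$ belongs to such a family. Then $f$ fixes $c$, as $f(c)$ encloses the same set. If $g$ fixes $c$, replace $c_0$ by $c$. If not, the curves in the orbit of $c$ bound disjoint disks. Add these to the $D_i$ and drop the disks they contain. In both cases we get a piece of smaller complexity, because an invariant open set that meets a minimal set contains it.
\end{proof}

Fix such a piece $\Sigma$.

\begin{lemma}\label{atoroidal}
Suppose $\Sigma$ has infinite type. If a curve $c$ is fixed by $h=f^ag^m$ with $m\neq0$, then $c$ can be isotoped off $\Sigma$.
\end{lemma}

\begin{proof}
Suppose not. Let $\mathcal C$ consist of the $c_i$ and the $A$-orbit of $c$. After passing to a power, $h$ fixes every curve of $\mathcal C$. If $c$ crosses none of them, then its orbit consists of disjoint interior curves that enclose $h$-invariant sets. The orbit is then finite, contrary to Lemma \ref{piece}.

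So $c$ crosses some $c'\in\mathcal C$. On a connected subsurface filled by finitely many curves of $\mathcal C$, the class $h$ has finite order, up to boundary twists. Pass to a power that is trivial on the subsurface $N_0$ filled by $c$ and $c'$. It is then trivial on every $A$-translate of $N_0$.

Consider the subsurface filled by the $c_i$ and finitely many of these translates. A finite order class that is trivial on a subsurface with nonabelian fundamental group is trivial. So $h$ fixes every boundary curve of our subsurface. These curves enclose $h$-invariant sets, so their number is bounded. Hence there is a largest such subsurface $N$, and it is $A$-invariant up to isotopy. Its boundary crosses no $c_i$, and contains no interior curve by Lemma \ref{piece}. Since $N$ contains $c$, it must contain $\Sigma$ up to isotopy. But $N$ is compact.
\end{proof}

Our next two lemmas show that if $f$ is nontrivial on $\Sigma$, then recurrence of $g$ produces a curve of the kind just excluded.

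\begin{lemma}\label{anosov}
Let $T\subset K\cup\{\infty\}$ be finite with $f_T$ pseudo-Anosov, and let $O$ be the orbit closure of a minimal triple of distinct points of $T$. Then for some $(x_1,x_2,x_3)\in O$, a curve separating $x_1$ from $x_2$ and $x_3$ is fixed by some $f^ag^m$ with $m\ne0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a fourth point.} Let $P$ be the complement of the given triple, and let $\phi$ be the pseudo-Anosov representative of $f_T$. On $P$ it is isotopic to the identity, so the trajectory of a periodic point has a class in $H_1(P)=\Z^2$.

Replace $\phi$ by a power that fixes a regular point $p$, with class $\alpha$. A homoclinic point of $p$ gives a loop that leaves along the unstable leaf and returns along the stable leaf. These loops generate $H_1(P)$, since every loop is homotopic to a chain of segments of the two dense leaves. Pick two with independent classes $\beta$ and $\beta'$. By shadowing, for large $k$ and all $0\leq a,b\leq3$, the map $\phi^k$ has a fixed point with class $k\alpha+a\beta+b\beta'$. Three lines cannot cover these sixteen classes, so one of the trajectories is essential and nonperipheral in $P$.

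Periodic points of $\phi$ in $S^2\setminus T$ persist under isotopy. So some power $F$ of $f$ has a fixed point in $P$ with the same trajectory class. Relative to the triple and this point, $F$ is pseudo-Anosov \cite{Kra}. It is therefore represented by a hyperbolic matrix $B$ acting on the pillowcase $\mathcal P=(\R^2/\Z^2)/\pm1$.

\emph{Step 2: an almost invariant map.} Consider pairs $(Q,\mu)$, where $Q$ is a quadruple of distinct fixed points of $F$ whose first three entries lie in $O$. Here $\mu$ is an isotopy class of homeomorphisms $S^2\to\mathcal P$ that take $Q$ to the ordered corners and $F_Q$ to the class of $B$.

The quadruples that occur form a compact set. This follows from local constancy, and from the fact that $F_Q$ is reducible when the fourth entry is very close to one of the others. The pairs form a covering space of this set. Its quotient by $F$ is a finite cover, because the centralizer of $B$ in the pure mapping class group is cyclic. Hence $g$ has a recurrent point $(Q,\mu)$ in the quotient. Write $Q=(x_1,x_2,x_3,x_4)$.

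By Franks' theorem \cite{Franks}, there is a map $\Phi\colon S^2\to\mathcal P$ with $\Phi F=B\Phi$. Its lift to the orbifold universal covers is the unique semiconjugacy at bounded distance from the lift of $\mu$. By uniqueness this lift is equivariant, and it depends naturally on $(Q,\mu)$. It also depends continuously on $(Q,\mu)$ in the uniform topology. Recurrence therefore gives elements $h_k=F^{a_k}g^{m_k}$, with $m_k>0$, such that
\[
h_kQ\to Q\qquad\text{and}\qquad \Phi\circ h_k^{-1}\to\Phi\ \text{ uniformly}.
\]
The map $\Phi$ sends $Q$ to the four corners, and sends $K\cup\{\infty\}$ into the finite set $\Fix(B)$.

\emph{Step 3: the curve.} Let $\psi(x)$ be the distance from $\Phi(x)$ to $\Phi(x_1)$. Consider small $r>0$, less than every positive value of $\psi$ on $K\cup\{\infty,x_4\}$. Let $X_r$ be the component of $\{\psi<r\}$ containing $x_1$. Let $W_r$ be the complement of the component of $S^2\setminus X_r$ containing $x_2$. This is an open disk that increases with $r$, and $\psi=r$ on its frontier.

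By equivariance, a loop in $X_r\setminus Q$ acts on the orbifold universal cover trivially or by a half-turn about a lift of $x_1$. No simple loop separating $x_2$ from $x_3$ does this. Hence $x_3\notin W_r$. So a simple closed curve in $W_r$ surrounding the compact set $W_r\cap(K\cup\{\infty\})$ defines a curve $c_r$ that separates $x_1$ from $x_2$ and $x_3$.

As $r$ ranges over a compact interval, the frontier of $W_r$ stays a definite distance from $K\cup\{\infty\}$. So we can find $r<r'<r''$ for which $W_r$ and $W_{r''}$ contain the same points of $K\cup\{\infty\}$. For large $k$ we have $X_r\subset h_kX_{r'}\subset X_{r''}$, and hence $W_r\subset h_kW_{r'}\subset W_{r''}$. All these disks define the same curve, so $h_k$ fixes $c_{r'}$.
\end{proof}

\begin{lemma}\label{inner}
If $\Sigma$ has infinite type, then $f$ acts on $\pi_1(\Sigma)$ by an inner automorphism.
\end{lemma}

\begin{proof}
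Write $\Sigma=S^2\setminus E$, where $E$ is the space of ends. It is a finite union of minimal sets of $g$. We first show that $f_T$ is trivial for every finite $T\subset E$.

Suppose some $f_T$ has a pseudo-Anosov component. This remains so when we add a nonisolated end to $T$, since forgetting punctures takes multitwists to multitwists. Keep this end, and one point from each of the other complementary regions of the component. We may thus assume that $f_T$ is pseudo-Anosov.

Represent the outer end by $\infty$ and the end $c_i$ by a point of $K\cap D_i$. By Section \ref{sec:tuples}, we may perturb the resulting tuple to be minimal. Apply Lemma \ref{anosov}, with the nonisolated end as first entry. The point $x_1$ it provides is an end of $\Sigma$. The points $x_2$ and $x_3$ do not lie in a common disk $D_i$ with $i\ge1$, and are not both outside $D_0$, because this condition is closed and invariant. So the curve cannot be isotoped off $\Sigma$, contradicting Lemma \ref{atoroidal}.

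Hence every $f_T$ is a multitwist. Suppose $f_{T_0}\neq1$, where we may take $T_0$ to be minimal. Represent $f$ by a homeomorphism of $(S^2,E)$. Cover $E$ by disjoint disks $V_j$ that meet $E$ and have boundary in $\Sigma$. Take them so small that $V_j\cup f^3(V_j)$ lies in the interior of a disk $W_j$ that has boundary in $\Sigma$ and contains at most one point of $T_0$.

Let $T\supset T_0$ meet every $V_j$, and let $f_T$ twist $n_k\neq0$ times about the curves $a_k$. Ivanov's inequality \cite[Lemma 4.2]{Ivanov} says that a multitwist $\tau$ with exponents $e_k$ satisfies
\[
i(\tau b,c)\geq\sum_k(|e_k|-2)\,i(b,a_k)\,i(a_k,c)-i(b,c).
\]
Take $\tau=f_T^3$, $b=\partial V_j$, and $c=\partial W_j$. We find that no $a_k$ crosses both $\partial V_j$ and $\partial W_j$. So every $a_k$ that is essential and nonperipheral in $S^2\setminus T_0$ can be isotoped off all the $V_j$, and thus determines an interior curve of $\Sigma$.

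Distinct curves in the complement of the $V_j$ remain distinct in $S^2\setminus T$. So the nonempty finite set $\mathcal R(T_0)$ of interior curves obtained in this way is the same for all large $T$, and does not depend on the $V_j$. It is locally constant in $T_0$, and $\mathcal R(gT_0)=g\mathcal R(T_0)$. Since $T_0$ is recurrent, a power of $g$ fixes an interior curve. This again contradicts Lemma \ref{atoroidal}.

So every $f_T$ is trivial. Isotope $f$ to be the identity near the outer end, put the basepoint there, and let $\rho$ be the loop about this end. For each $T$ containing the outer end and at least two others, $f$ acts on $\pi_1(S^2\setminus T)$ as conjugation by a power of $\rho$. The power does not change when $T$ is enlarged. Every nontrivial element of $\pi_1(\Sigma)$ survives in some $\pi_1(S^2\setminus T)$, so $f$ acts on $\pi_1(\Sigma)$ by the same conjugation.
\end{proof}

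\begin{proof}[Proof of Proposition \ref{lift}]
Induct on the number of minimal sets. Suppose one of them, $K_0$, is connected. By the Cartwright--Littlewood theorem, $g$ has a fixed point in a bounded component $U_0$ of $\R^2\setminus K_0$. This is an open disk, it is invariant under $A$, and $\Fix(g)\cap U_0$ is compact. If $K$ misses $U_0$, take $U=U_0$. Otherwise apply the inductive hypothesis to $K\cap U_0$ in the plane $U_0$.

If none is connected, let $U$ be the unbounded component of $\R^2\setminus K$. Then $g$ fixes no end of $U$ other than $\infty$. Indeed, the frontier of an invariant component of $\R^2\setminus U$ would be an invariant continuum in $K$, and hence a minimal set. Passing to the end compactification of $U$, we may assume that $K$ is totally disconnected and $U=S$.

Isotope $f$ and $g$ to preserve the piece $\Sigma$. We claim that they have lifts to $\wt\Sigma$ that induce commuting automorphisms of $\pi_1(\Sigma)$, with the lift of $g$ good.

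Suppose $\Sigma$ has infinite type. Fill in the outer end. By Lemma \ref{two}, some class of nonzero index does not contain the added point. It splits into finitely many classes in $\Sigma$, one of which has nonzero index. A nontrivial element of its centralizer cannot be peripheral at the outer end, as the class would then be equivalent to the added point. It cannot be peripheral elsewhere, as $g$ fixes no other end. So it would fill a compact subsurface that is invariant under $g$, and a power of $g$ would fix an interior curve. By Lemma \ref{atoroidal}, the lift is therefore good. By Lemma \ref{inner}, some lift of $f$ acts trivially on $\pi_1(\Sigma)$, and the claim follows.

Suppose $\Sigma$ has finite type. By Lemma \ref{piece}, each element of $A$ is periodic or pseudo-Anosov on $\Sigma$. The image of $A$ is then finite or virtually cyclic, and is realized by a group of periodic and pseudo-Anosov homeomorphisms \cite[Section 2]{FHP1}. Fill in the inner ends to get an action on a plane. A nontrivial element of finite order has a unique fixed point there, which the whole group fixes. If there is no such element, the group is cyclic and has a fixed point by Brouwer's theorem. Since $g$ moves every inner end, the fixed point lies in $\Sigma$. The lifts fixing a point above it commute, and that of $g$ is good. Lemma \ref{compact} now gives the claim.

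Extend the two lifts to $\wt S$. The lift of $g$ has trivial centralizer in $\pi_1(\Sigma)$, so it preserves no boundary line of $\wt\Sigma$. Hence it has no fixed points outside $\wt\Sigma$. Its fixed set is compact and nonempty, so its centralizer in $\pi_1(S)$ is trivial, and it is good. Undo the isotopies to get lifts $\wt f$ and $\wt g$ of the original maps. By Lemma \ref{compact}, $\wt g$ is good. The commutator of $\wt f$ and $\wt g$ is a deck transformation that centralizes the nonabelian group $\pi_1(\Sigma)$, and so is trivial.
\end{proof}

\subsection{From a bounded orbit to a fixed point}\label{sec:fixed}

If Proposition \ref{lift} applied to $K=\Fix(f)$, then Brouwer's theorem for $\wt f$ would give a contradiction at once. The next lemma shows that finitely many fixed points are enough for this purpose.

Let $L\subset\R^2\setminus\Fix(f)$ be compact, nonempty, and $f$-invariant, and let $T\subset\Fix(f)$ be closed. Say that $L$ \emph{collapses rel $T$} if it lies in one component $U$ of $\R^2\setminus T$, and there are a continuous section $\sigma\colon L\to\wt U$ and a lift $\wt f$ with $\wt f\sigma=\sigma f$. Then $L$ also collapses rel every closed subset of $T$.

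For finite sets, collapsing is an open condition. To see this, take a closed disk $D\supset\sigma(L)$ in $\wt U$, and a larger one $D'$ containing $D\cup\wt f(D)$. If a finite set $T'\subset\Fix(f)$ lies in a small neighborhood of $T\cup\{\infty\}$, it misses the projection of $D'$. Lifting this projection to the universal cover of $\R^2\setminus T'$ shows that $L$ collapses rel $T'$.

\begin{lemma}\label{finite}
There is a finite set $T\subset\Fix(f)$ such that $L$ does not collapse rel $T$.
\end{lemma}

\begin{proof}
Suppose not. Call $z$ a \emph{center} for $T$ if the lift in some collapse rel $T$ fixes a point above $z$. By Brouwer's theorem every finite $T$ has a center, and a center for $T$ is a center for each of its subsets. So some $t\in\Fix(f)\cup\{\infty\}$ is a limit of centers for every finite $T$.

Let $x_0=t$ if $t\neq\infty$, and let $x_0$ be any fixed point otherwise. Let $x_1$ be a center for $\{x_0\}$. Choose a maximal unlinked set $F\supset\{x_0,x_1\}$ and an isotopy fixing $F$. We call the lifts of $f$ determined by this isotopy \emph{natural}.

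Let $T$ be finite with $\{x_0,x_1\}\subset T\subset F$. We claim that $L$ collapses rel $T$ using the natural lift. Choose a center so close to the puncture $t$ that its trajectory stays in a punctured disk about $t$. The corresponding lift differs from the natural one by a power of a loop about $t$. Now pass to the universal cover of the annulus $\R^2\setminus\{x_0\}$, where that loop generates the deck group. Only one lift there has an invariant section over $L$. It fixes a point above $x_1$, so it is the natural lift. Hence the power is zero, which proves the claim.

Let $V$ be a component of $\R^2\setminus F$ that meets $L$. Choose a compact connected subsurface $N\subset V$ that contains the trajectories of $L\cap V$, and whose bounded complementary disks all meet $F$. Choose $T$ as above meeting each of these disks. Then $N$ is $\pi_1$-injective both in $\R^2\setminus T$ and in $V$. By the claim, the lifted trajectories of some orbit in $L\cap V$ stay in a compact part of $\wt N$. So the natural lift to $\wt V$ has a bounded orbit, and therefore a fixed point. This contradicts the maximality of $F$.
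\end{proof}

\begin{prop}\label{planar}
Let $f$ and $g$ be commuting homeomorphisms of $\R^2$. If $f$ has a fixed point with bounded $g$-orbit, then $f$ and $g$ have a common fixed point.
\end{prop}

\begin{proof}
Suppose not. Apply Proposition \ref{lift} to a compact minimal set of $g$ in $\Fix(f)$, and replace $f$ and $g$ by the lifts it provides. These still have no common fixed point, and $\Fix(g)$ is now compact and nonempty. So $g$ has finitely many Nielsen classes in $\R^2\setminus\Fix(f)$. Let $\mathcal L$ be the finite set of nonempty $f$-invariant unions of these classes.

For $L\in\mathcal L$, choose $T$ by Lemma \ref{finite}. Since $g$ preserves $L$ and commutes with $f$, the set $L$ does not collapse rel any $g^k(T)$. View $T$ as a tuple in $S^2$, and let $T_L$ be a minimal tuple in its orbit closure. By openness, $L$ does not collapse rel $T_L\setminus\{\infty\}$. In particular this set is nonempty. Each of its points lies in a compact minimal set of $g$ in $\Fix(f)$. Let $K$ be the union of these minimal sets over all $L\in\mathcal L$.

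Apply Proposition \ref{lift} to $K$. The set $\Fix(\wt g)$ is invariant under $\wt f$, and projects homeomorphically onto a member $L$ of $\mathcal L$. So $L$ collapses rel $K$, and hence rel $T_L\setminus\{\infty\}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By doubling along the boundary and passing to the orientation cover, we may assume that $M=\Hy/\Gamma$ is closed and oriented. Lifting the isotopies gives lifts of $f$ and $g$ that commute with $\Gamma$. Their commutator is central in $\Gamma$, so they define an action of $A=\Z^2$. By Theorem \ref{bounded}, some primitive $v\in A$ has a fixed point with bounded orbit. Complete $v$ to a basis $(v,w)$ of $A$, and apply Proposition \ref{planar} to $v$ and $w$. The resulting point is fixed by all of $A$, so its projection is fixed by $f$ and $g$.
\end{proof}

\section{The proof of Theorem \ref{B}}

By doubling, passing to the orientation cover, and taking powers, we may assume that $M$ is closed and oriented and that $f$ and $g$ preserve orientation. We seek a finite orbit for the action of $A=\Z^2$, and we are free to pass to subgroups of finite index.

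We will use the following observation twice. Let $U$ be an $A$-invariant open subsurface covered by the plane. Suppose that a nonzero $h\in A$ has compact fixed set in $U$ and has a good lift $\wt h$. Then $A$ permutes the finitely many Nielsen classes of $h$, so some $h'\in A$ independent of $h$ preserves the class of $\wt h$. A lift of $h'$ then commutes with $\wt h$ and preserves the compact set $\Fix(\wt h)$. By Proposition \ref{planar},  $h$ and $h'$ have a common fixed point, whose $A$-orbit is finite.

\subsection{Higher genus}
After passing to finite index, every element of $A$ is either pseudo-Anosov on some subsurface or a multitwist \cite{Ivanov}. If some element is of the first kind, then an interior periodic point of its pseudo-Anosov component gives a good lift of one of its powers, and the observation applies.

Otherwise $A$ acts by multitwists along a common multicurve. We may assume that the exponent of each curve is a nonzero homomorphism $A\to\Z$. Let $\Sigma_0$ be a complementary component, possibly all of $M$, and let $\Gamma=\pi_1(\Sigma_0)$. Each element of $A$ has a unique lift to $\Hy$ commuting with $\Gamma$, and these lifts define an action of $A$.

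All but finitely many primitive $v\in A$ twist about every curve. For such a $v$, consider the standard representative, which is the identity outside annular neighborhoods of the curves. Its lift fixes exactly a copy of $\wt\Sigma_0$, so its centralizer in $\pi_1(M)$ is $\Gamma$. Just outside this copy, it moves points parallel to the boundary. Hence this lift is admissible on $\Hy/\Gamma$. By Lemma \ref{compact}, the fixed points stay in a compact part of $\Hy/\Gamma$ during an isotopy back to $v$, so $v$ is admissible too. Theorem \ref{bounded} and Proposition \ref{planar} now give a fixed point for $A$.

\subsection{The sphere}
Let $K\subset\Fix(f)$ be a minimal set of $g$, which we may assume is not a point. Let $U$ be a component of $S^2\setminus K$ that meets $\Fix(g)$. It is invariant under $A$, and $\Fix(g)\cap U$ is compact. By minimality its frontier is $K$, so $g$ acts minimally on its ends. If $U$ has one end, it is a plane, and Proposition \ref{planar} applies with $f$ and $g$ exchanged. Otherwise $g$ fixes no end. Lemma \ref{two}, applied to the end compactification of $U$, then gives a good lift, and the observation applies. This proves Theorem \ref{B}.\qed

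\section{Sharpness of results}

The condition $\chi(M)\neq0$ cannot be dropped. The torus, annulus, M\"obius band, and Klein bottle all carry circle actions without fixed points, and an irrational element of such an action has no periodic points.

Periodic points cannot be replaced by fixed points in Theorem \ref{B}, since a nontrivial deck transformation of a finite cover of closed surfaces has no fixed point. This example also shows that the isotopy hypothesis in Theorem \ref{A} is needed. Finally, Theorem \ref{A} fails on the sphere, where half-turns about two perpendicular axes commute and have no common fixed point.

\begin{thebibliography}{BLFM13}

\bibitem[BCL20]{BCL} F. B\'eguin, S. Crovisier, and F. Le Roux, \emph{Fixed point sets of isotopies on surfaces}, J. Eur. Math. Soc. 22 (2020); arXiv:1610.00686.

\bibitem[BLFM13]{BFLM} F. B\'eguin, P. Le Calvez, S. Firmo, and T. Miernowski, \emph{Des points fixes communs pour des diff\'eomorphismes de $S^2$ qui commutent et pr\'eservent une mesure de probabilit\'e}, J. Inst. Math. Jussieu 12 (2013); arXiv:1107.0817.

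\bibitem[Bon89]{Bon89} C. Bonatti, \emph{Un point fixe commun pour des diff\'eomorphismes commutants de $S^2$}, Ann. of Math. 129 (1989).

\bibitem[Bon90]{Bon90} C. Bonatti, \emph{Diff\'eomorphismes commutants des surfaces et stabilit\'e des fibrations en tores}, Topology 29 (1990).

\bibitem[Bro12]{Brouwer} L. E. J. Brouwer, \emph{Beweis des ebenen Translationssatzes}, Math. Ann. 72 (1912).

\bibitem[BK84]{BK} M. Brown and J. M. Kister, \emph{Invariance of complementary domains of a fixed point set}, Proc. Amer. Math. Soc. 91 (1984).

\bibitem[Buc24]{Buck} E. Buckminster, \emph{Periodic points of endperiodic maps}, arXiv:2409.05963.

\bibitem[CL51]{CL} M. L. Cartwright and J. E. Littlewood, \emph{Some fixed point theorems}, Ann. of Math. 54 (1951).

\bibitem[Eps66]{Epstein} D. B. A. Epstein, \emph{Curves on $2$-manifolds and isotopies}, Acta Math. 115 (1966).

\bibitem[FM12]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

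\bibitem[Fir05]{Firmo} S. Firmo, \emph{A note on commuting diffeomorphisms on surfaces}, Nonlinearity 18 (2005); arXiv:math/0408010.

\bibitem[Fra70]{Franks} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.

\bibitem[FHP07a]{FHP1} J. Franks, M. Handel, and K. Parwani, \emph{Fixed points of abelian actions on $S^2$}, Ergodic Theory Dynam. Systems 27 (2007); arXiv:math/0509574.

\bibitem[FHP07b]{FHP2} J. Franks, M. Handel, and K. Parwani, \emph{Fixed points of abelian actions}, J. Mod. Dyn. 1 (2007).

\bibitem[Han92]{Handel} M. Handel, \emph{Commuting homeomorphisms of $S^2$}, Topology 31 (1992).

\bibitem[HT85]{HT} M. Handel and W. P. Thurston, \emph{New proofs of some results of Nielsen}, Adv. Math. 56 (1985).

\bibitem[Iva92]{Ivanov} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

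\bibitem[Jia98]{Jiang} B. Jiang, \emph{Bounds for fixed points on surfaces}, Math. Ann. 311 (1998).

\bibitem[JWZ11]{JWZ} B. Jiang, S. Wang, and Q. Zhang, \emph{Bounds for fixed points and fixed subgroups on surfaces and graphs}, Algebr. Geom. Topol. 11 (2011).

\bibitem[Kra81]{Kra} I. Kra, \emph{On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces}, Acta Math. 146 (1981).

\bibitem[Lim64]{Lima} E. L. Lima, \emph{Common singularities of commuting vector fields on $2$-manifolds}, Comment. Math. Helv. 39 (1964).

\bibitem[Rib21]{Ribon} J. Rib\'on, \emph{Fixed points of nilpotent actions on surfaces of negative Euler characteristic}, arXiv:2101.04871.

\end{thebibliography}

\end{document}
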